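\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{\sc Remark}
\newtheorem{example}[lemma]{\sc Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\RL}{\mathcal{R}\mathcal{L}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\ev}{\mathrm{ev}}
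\DeclareMathOperator*{\colim}{colim}

\title{Lie models and chain coalgebras of arbitrary spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the space obtained by integrating the absolute partition $\mathcal{L}_\infty$ model of an arbitrary simplicial set, over an arbitrary field of characteristic $p$. Over a separably closed field it is the Bousfield--Kan $p$-completion, and over a finite field it is the free loop space of this completion. We deduce a necessary and sufficient condition for the unit of the integration adjunction to be an $\Fp$-equivalence. This property was previously known for nilpotent spaces over separably closed fields.

\medskip

The method applies to $\mathbb{E}_\infty$-coalgebras of chains over other rings. Over the integers, it shows that nilpotent spaces with equivalent chain coalgebras are weakly equivalent, with no finite type assumption. For a general space, the chain coalgebra carries exactly the information of the Bousfield--Kan tower. We show by an example that it does not determine the mod $p$ homology localization.
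\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Since the work of Quillen and Sullivan, algebraic models of spaces have come in adjoint pairs. One functor builds an algebraic object from a space $X$, the other realizes this object as a space, and the unit of the adjunction measures what the model has retained. For nilpotent $X$ one expects the unit to be a localization. For other spaces there are several candidates, since the Bousfield--Kan completion and Bousfield's homology localization need not agree.

\medskip

\textbf{Lie models in characteristic zero.} Over $\Q$ the answer is known. F\'elix, Fuentes and Murillo \cite{FFM} identified the realization of the complete Lie model of a space with its Bousfield--Kan $\Q$-completion, up to an extra point. Campos and Fuentes \cite{CF} recently obtained the unpointed statement using curved Lie algebras.

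\medskip

\textbf{Lie models in positive characteristic.} Over a field $\kk$ of characteristic $p$, Roca i Lucio \cite{RiL} constructed an adjunction $\mathcal{L}\dashv\mathcal{R}$ between simplicial sets and curved absolute partition $\mathcal{L}_\infty$-algebras, together with a pointed version $\mathcal{L}_*\dashv\mathcal{R}_*$. Building on Mandell's theorem \cite{Man01}, he proved that the unit is an $\Fp$-equivalence when $\kk$ is algebraically closed and $X$ is connected, nilpotent and of finite type \cite[Theorem D]{RiL}. A remark there states, without proof, that the unit is the Bousfield--Kan completion for connected spaces of finite type.

\medskip

Bachmann and Burklund \cite{BB} then showed that over a separably closed field, the chains functor to $\mathbb{E}_\infty$-coalgebras is fully faithful on all nilpotent $p$-complete spaces. Petersen, Roca i Lucio and Yalin \cite[Theorem 5.6]{PRY} transported this to Lie models by means of a rectification theorem. To our knowledge, nilpotent spaces over separably closed fields are the largest range treated so far.

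\medskip

\textbf{Main results.} We remove the hypotheses on both the space and the field. Let $X^\wedge_p$ be the Bousfield--Kan $p$-completion of $X$, and let $X_s$ be the $s$-th Postnikov truncation of the $s$-th stage of its Bousfield--Kan tower. Write $\wp(a)=a-a^p$.

\begin{theoremintro}[Theorem \ref{thm:fields}]\label{A}
Let $\kk$ be a field of characteristic $p$ with absolute Galois group $G$, and let $X$ be any simplicial set. There is a natural weak equivalence
\[
\RL(X)\simeq \operatorname*{holim}_s\ \operatorname*{hocolim}_{U}\ \Map\big(B(G/U),X_s\big),
\]
where $U$ runs over the open normal subgroups of $G$. If $d=\dim_{\Fp}\kk/\wp(\kk)$ is finite, then
\[
\RL(X)\simeq\Map\Big(\bigvee\nolimits_d S^1,\,X^\wedge_p\Big).
\]
In particular, if $\wp(\kk)=\kk$, then the unit $X\to\RL(X)$ is the Bousfield--Kan $p$-completion. The same formulas hold for $\mathcal{R}_*\mathcal{L}_*(X)$ when $X$ is pointed.
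\end{theoremintro}

This determines the exact range of validity of \cite[Theorem D]{RiL}. Recall that $X$ is \emph{$p$-good} if $X\to X^\wedge_p$ is an $\Fp$-equivalence.

\begin{theoremintro}[Theorem \ref{thm:sharp}]\label{B}
The unit $X\to\RL(X)$ is an $\Fp$-equivalence if and only if $\wp(\kk)=\kk$ and $X$ is $p$-good, or every component of $X$ is $\Fp$-acyclic.
\end{theoremintro}

\textbf{Other coefficient rings.} For a commutative ring $A$, let $A[X]$ be the $\mathbb{E}_\infty$-coalgebra of chains on $X$, and let $\T_A(X)$ be the space of coalgebra maps $A\to A[X]$. It controls all maps between chain coalgebras, because $\Map(A[X],A[Y])\simeq\Map(X,\T_A(Y))$. For a field, $\T_\kk(X)$ is $\RL(X)$. We compute $\T_A$ for every ring in which $p$ is nilpotent (Theorem \ref{thm:rings}), and then for the integers.

\begin{theoremintro}[Theorem \ref{thm:integral}]\label{C}
Let $X$ be a connected space, let $\Z_\infty X$ be its Bousfield--Kan $\Z$-completion, and set $\widehat X=\prod_pX^\wedge_p$. There is a natural equivalence
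\[
\T_\Z(X)\simeq \Z_\infty X\times_{\widehat X}\widehat X^{S^1}.
\]
\end{theoremintro}

\textbf{What chains remember.} These computations classify chain coalgebras. They also refute the natural guess that the chain coalgebra of an arbitrary space determines its mod $p$ homology localization.

\begin{theoremintro}[Theorems \ref{thm:classification} and \ref{thm:example}]\label{D}\leavevmode
\begin{enumerate}
\item Two connected spaces have equivalent chain coalgebras over $\Z$ (respectively, over a given field of characteristic $p$) if and only if their truncated Bousfield--Kan towers over $\Z$ (respectively, over $\Fp$) are equivalent pro-spaces.
\item Two nilpotent spaces are weakly equivalent if and only if their integral chain coalgebras are equivalent.
\item There are two spaces with equivalent chain coalgebras over every field of characteristic $p$ whose mod $p$ homology localizations are not equivalent.
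\end{enumerate}
\end{theoremintro}

For nilpotent spaces of finite type, the cochain versions of Theorems \ref{C} and \ref{D}(2) are due to Mandell \cite{Man06}, whose use of the arithmetic square we follow. Working with pro-objects, and passing to infinite-dimensional vector spaces through polynomial functors, are ideas of \cite{BB}. We add three ingredients. We let the coefficients range over lax monoidal functors, which makes descent and fracture formal. We show that $\T_A$ is continuous along the Bousfield--Kan tower. Finally, a Yoneda argument glues the rational and $p$-adic answers without finiteness assumptions. We do not describe the essential image of the chains functor. Over $\Z$ our results concern coalgebras only, since $\mathcal{L}$ is defined over fields.

\subsection*{Conventions}
We work with $\infty$-categories: limits, colimits and tensor products are derived, and gradings are homological. Coalgebras are counital $\mathbb{E}_\infty$-coalgebras. The letter $\Lambda$ denotes $\Z$ or $\Fp$.

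\medskip

A space is \emph{$\Lambda$-Postnikov} if it is obtained from a point by finitely many times taking the fiber of a map to some $K(M,n)$, with $M$ a $\Lambda$-module and $n\geq2$. A \emph{$\Lambda$-approximation} of $X$ is a tower $(Z_s)$ under $X$ such that $H_i(X;\Lambda)\to\{H_i(Z_s;\Lambda)\}$ is an isomorphism of pro-groups for every $i$. For connected $X$, let $(\Lambda_sX)$ be the Bousfield--Kan tower and set $X^\Lambda_s=\tau_{\leq s}\Lambda_sX$ for $s\geq1$. By Dror \cite{Dro} and Bousfield--Kan \cite[III.5--6]{BK}:
\begin{quote}
\emph{the tower $(X^\Lambda_s)$ is a natural $\Lambda$-approximation of $X$ by $\Lambda$-Postnikov spaces, with limit $\Lambda_\infty X$.}
\end{quote}
We write $X_s=X_s^{\Fp}$ and $X^\wedge_p=(\Fp)_\infty X$, and apply these constructions to disconnected spaces one component at a time.

\medskip

If a functor $F$ from connected spaces to spaces satisfies $F(*)\simeq*$, then by the Yoneda lemma there is an essentially unique natural map $X\to F(X)$. Natural equivalences between such functors are therefore automatically compatible with units.

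\section{Points of chain coalgebras}

In this section we identify $\RL$ with $\T_\kk$, extend $\T$ to more general coefficients, and reduce its computation to Eilenberg--MacLane spaces.

\subsection{Comparison with the integration functor}

\begin{proposition}\label{prop:comparison}
For every field $\kk$ there is a natural equivalence $\RL(X)\simeq\T_\kk(X)$ under $X$. If $X$ is pointed, then also $\mathcal{R}_*\mathcal{L}_*(X)\simeq\T_\kk(X)$.
\end{proposition}

\begin{proof}
By \cite[Sections 1.4 and 2.1]{RiL}, we have $\mathcal{L}=\widehat\Omega_\iota C^c_*$ and $\mathcal{R}=\overline{\mathcal{R}}\widehat{\mathrm{B}}_\iota$. Here $C^c_*\dashv\overline{\mathcal{R}}$ is a Quillen adjunction between simplicial sets and dg coalgebras over a cofibrant $\mathbb{E}_\infty$-operad, whose weak equivalences are the quasi-isomorphisms, and $\widehat\Omega_\iota\dashv\widehat{\mathrm{B}}_\iota$ is a Quillen equivalence. All coalgebras are cofibrant and all algebras are fibrant, so $C\to\widehat{\mathrm{B}}_\iota\widehat\Omega_\iota C$ is a fibrant replacement. Hence $\RL(X)$ is the derived mapping space from $C^c_*(*)$ to $C^c_*(X)$. By \cite[Theorems B--D]{PRY}, these dg coalgebras present the $\infty$-category of coalgebras over $\kk$, and $C^c_*$ presents $\kk[-]$. This gives the first claim.

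In the pointed case the same results give a mapping space of non-counital coalgebras, or equivalently of coalgebras under $\kk$ \cite[5.4.4.10]{HA}. It is $\Map_{\kk/}(\kk[S^0],\kk[X])\simeq\T_\kk(X)$.
\end{proof}

\subsection{Coefficient systems}
Let $\C$ be the category of bounded below $\Lambda$-modules, regarded as small in a larger universe. Put $\D=\operatorname{Ind}(\C^{\mathrm{op}})$. This is the opposite of the category of pro-objects of $\C$, and also the category of exact functors from $\C$ to spectra. It is presentably symmetric monoidal under Day convolution, and its commutative algebras are the exact lax symmetric monoidal functors \cite[Sections 2.2.6 and 4.8.1]{HA}. The Yoneda embedding $y:\C^{\mathrm{op}}\to\D$ is exact and symmetric monoidal, so it takes coalgebras to algebras. The internal hom of $\D$ satisfies $\hom(yQ,E)=E(Q\otimes-)$.

\begin{definition}[Coefficient system]
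A \emph{coefficient system} is a commutative algebra $E$ in $\D$ which takes connective modules to connective spectra. We set
\[
\T_E(X)=\Map_{\mathsf{CAlg}(\D)}\big(y\Lambda[X],E\big).
\]
\end{definition}

The assignment $E\mapsto\T_E$ preserves limits, and limits of algebras in $\D$ are computed pointwise on $\C$.

\begin{example}
A connective $\mathbb{E}_\infty$-algebra $A$ over $\Lambda$ defines the coefficient system $E=A\otimes_\Lambda-$, and $\T_E=\T_A$. Indeed, let $\D_A$ be the analogue of $\D$ for $A$-modules. Base change induces a symmetric monoidal functor $\D\to\D_A$, whose right adjoint sends the unit $yA$ to $E$. So $\T_E(X)$ is the space of algebra maps $yA[X]\to yA$, and $y$ is fully faithful. In particular, for an $\Fp$-algebra we may use either value of $\Lambda$.
\end{example}

A map $f$ in $\D$ is \emph{$E$-invisible} if $\hom(f,E)$ is an equivalence. Every object of $\D$ has the form $\colim_\alpha yQ_\alpha$ for a cofiltered diagram $(Q_\alpha)$ in $\C$, and the pro-groups $\{\pi_iQ_\alpha\}$ depend only on the object. We call the object \emph{negligible} if they all vanish.

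\begin{lemma}\label{lem:invisible}
Let $E$ be a coefficient system and let $f:R\to R'$ be a map of commutative algebras in $\D$.
\begin{enumerate}
\item If $f$ is $E$-invisible, then $\Map_{\mathsf{CAlg}(\D)}(R',E)\to\Map_{\mathsf{CAlg}(\D)}(R,E)$ is an equivalence.
\item If the cofiber of $f$ is negligible, then $f$ is $E$-invisible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Invisible maps are closed under composition, colimits and tensoring with any object. They are thus preserved by the free algebra functor $\Sym=\bigoplus_m(-)^{\otimes m}_{h\mathbb{S}_m}$. The monadic bar resolution of $R$ gives $\Map_{\mathsf{CAlg}(\D)}(R,E)\simeq\Tot\Map_\D(\Sym^{\circ\bullet}R,E)$, and $f$ induces an equivalence in each cosimplicial degree.

(2) Write the cofiber as $\colim yQ_\alpha$, and fix $j$ and $\alpha$. The module $\tau_{\leq j}Q_\alpha$ has homotopy in a finite range $[a,j]$. Choose a transition map $Q_\beta\to Q_\alpha$ which vanishes on $\pi_i$ in this range. Since $\Lambda$ is hereditary, the map $Q_\beta\to\tau_{\leq j}Q_\alpha$ is an element of $\prod_{a\leq i\leq j}\operatorname{Ext}^1(\pi_{i-1}Q_\beta,\pi_iQ_\alpha)$. It is killed by a further transition map which vanishes on these finitely many groups $\pi_{i-1}$. So the pro-object $\{\tau_{\leq j}Q_\alpha\}$ is zero for every $j$. Since $E$ preserves connectivity, for every $M$ in $\C$ we get
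\[
\lim_\alpha E(Q_\alpha\otimes M)\simeq\lim_j\lim_\alpha E(\tau_{\leq j}Q_\alpha\otimes M)\simeq0.\qedhere
\]
\end{proof}

\subsection{Continuity and d\'evissage}

\begin{proposition}\label{prop:formal}
Let $E$ be a coefficient system over $\Lambda$.
\begin{enumerate}
\item The functor $\T_E$ preserves the point, and pullbacks over a simply connected base.
\item If $(Z_s)$ is a $\Lambda$-approximation of $X$, then $\T_E(X)\simeq\lim_s\T_E(Z_s)$. In particular, $\T_E$ inverts $\Lambda$-homology equivalences.
\item If $A$ is a commutative ring with exactly two idempotents, and $X_{(i)}$ are the components of $X$, then $\T_A(X)\simeq\coprod_i\T_A(X_{(i)})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The algebra $y\Lambda$ is initial. Let $X\to Z\leftarrow Y$ be maps with $Z$ simply connected. The pushout $y\Lambda[X]\otimes_{y\Lambda[Z]}y\Lambda[Y]$ is the realization of $y\Lambda[X\times Z^\bullet\times Y]$. As partial totalizations are finite limits, its underlying object is $\colim_s y\Tot_s\Lambda[X\times Z^\bullet\times Y]$. The Eilenberg--Moore theorem \cite{EM} identifies the full totalization with $\Lambda[X\times_ZY]$. The fiber of $\Tot_s\to\Tot_{s-1}$ is
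\[
\Sigma^{-s}\Lambda[X]\otimes\widetilde\Lambda[Z]^{\otimes s}\otimes\Lambda[Y],
\]
where $\widetilde\Lambda[Z]$ denotes reduced chains, and it is $s$-connective. Hence the map from the pushout to $y\Lambda[X\times_ZY]$ has negligible cofiber, and Lemma \ref{lem:invisible} applies.

(2) The cofiber of $\colim_sy\Lambda[Z_s]\to y\Lambda[X]$ is $\colim_syQ_s$, where $Q_s$ is the fiber of $\Lambda[X]\to\Lambda[Z_s]$. It is negligible by the long exact sequence of pro-groups.

(3) A point of $\T_A(X)$ determines a group-like element of $H_0(X;A)$. Its coordinates are orthogonal idempotents with sum $1$, so it is the class of a single component $X_{(i)}$. The algebra $y\Lambda[X]$ is the product of $y\Lambda[X_{(i)}]$ and $y\Lambda[X\smallsetminus X_{(i)}]$, and the projection to the first factor inverts the idempotent $(1,0)$. So $\T_A(X_{(i)})$ is the union of the components of $\T_A(X)$ on which this idempotent is sent to $1$.
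\end{proof}

\begin{lemma}\label{lem:devissage}
Let $F\to F'$ be a natural transformation between functors from connected spaces to spaces which satisfy Proposition \ref{prop:formal}(1). Suppose it is an equivalence on $K(M,n)$ for all free $\Lambda$-modules $M$ and all $n\geq2$. Then it is an equivalence on all $\Lambda$-Postnikov spaces. If both functors also satisfy Proposition \ref{prop:formal}(2), then it is an equivalence on all connected spaces.
\end{lemma}

\begin{proof}
Any $\Lambda$-module has a free resolution $0\to M_1\to M_0\to M\to0$, and $K(M,n)$ is the fiber of $K(M_1,n+1)\to K(M_0,n+1)$. The first claim follows by induction on the number of stages. For the second, use the approximation $(X^\Lambda_s)$.
\end{proof}

\section{Eilenberg--MacLane spaces}

We now compute $\T_E(K(M,n))$ for free modules $M$ of arbitrary rank, first in characteristic $p$ and then rationally. In both cases the finite rank result is known, and the task is to make it uniform in the rank.

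\subsection{Functors of finite degree}\label{sub:degree}
Let $\mathsf{P}$ be the category of finite sets and partial injections, and let $F$ be a functor from $\mathsf{P}$ to abelian groups. Extend $F$ to all sets by $F(I)=\colim_{J\subseteq I}F(J)$, with $J$ finite. The partial identities act by commuting idempotents, and give a decomposition
\[
F(I)=\bigoplus_{S\subseteq I\text{ finite}}F_S,
\]
natural in $F$. Here $F_S\subseteq F(S)$ is the subgroup killed by the partial identities of the proper subsets of $S$. We say that $F$ has \emph{degree at most $d$} if $F_S=0$ for $|S|>d$. Functors of finite degree are closed under subquotients, extensions and tensor products. The decomposition shows the following for $F$ of degree at most $d$.
\begin{enumerate}
\item[(a)] A natural transformation $F'\to F$ which vanishes on a set with $d$ elements vanishes on every set.
\item[(b)] If $F$ is finite on a set with $d$ elements, then one nonzero integer annihilates all the groups $F(I)$.
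\end{enumerate}
For $n\geq1$, the functor $J\mapsto H_i(K(\Lambda[J],n);\Lambda)$ has degree at most $i$. Indeed, for nonempty $S$ its summand $F_S$ is $\widetilde H_i(K(\Lambda,n)^{\wedge S};\Lambda)$.

\subsection{Coefficients of characteristic $p$}
Let $x$ be the generator of $\Sigma^{-n}\Fp$, and let $P^0x\in\pi_{-n}\Sym^p(\Sigma^{-n}\Fp)$ be the class representing the zeroth Steenrod operation. This operation commutes with suspension and is the identity on the cohomology of spaces. On an $\mathbb{E}_\infty$-algebra over $\Fp$ it is the $p$-th power on $\pi_0$, and it vanishes on $\pi_i$ for $i>0$. We use the following result.

\begin{theorem}[{\cite[Section 6]{Man01}, \cite[Section 2.2]{DAG}}]\label{thm:Mandell}
Let $n\geq2$, and let $R$ be the $\mathbb{E}_\infty$-algebra obtained from $\Sym(\Sigma^{-n}\Fp)$ by attaching a cell which kills $x-P^0x$. The map $R\to C^*(K(\Fp,n);\Fp)$ sending $x$ to the fundamental class is an equivalence.
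\end{theorem}

This map is unique up to homotopy, since $H^{n-1}(K(\Fp,n);\Fp)=0$. When $B$ is a field, the next statement follows from the Artin--Schreier pullback square of \cite{BB}. We adapt their polynomiality argument so that it covers all connective $B$.

\begin{proposition}\label{prop:AS}
Let $B$ be a connective $\mathbb{E}_\infty$-algebra over $\Fp$, let $V$ be an $\Fp$-vector space and let $n\geq2$. The space $\T_B(K(V,n))$ is connected, and its only possibly nonzero homotopy groups are
\[
\pi_n=V\otimes\ker(\wp|\pi_0B)\qquad\text{and}\qquad\pi_{n-1}=V\otimes\operatorname{coker}(\wp|\pi_0B).
\]
These identifications are natural in $B$, and the unit induces $v\mapsto v\otimes1$ on $\pi_n$.
\end{proposition}

\begin{proof}
Take $\Lambda=\Fp$. Let $\C'$ be the category of uniformly bounded below functors from $\mathsf{P}$ to $\Fp$-modules, each of whose homotopy groups has finite degree. It is stable and closed under pointwise tensor products. Put $\D'=\operatorname{Ind}(\C'^{\mathrm{op}})$. For any set $I$, the functor $F\mapsto\colim_{J\subseteq I}F(J)$ is exact and symmetric monoidal. It induces a colimit-preserving symmetric monoidal functor $\ev_I:\D'\to\D$.

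Let $u$ be the colimit-preserving symmetric monoidal functor from $\Fp$-modules to $\D$, or to $\D'$, such that $u(M^\vee)=yM$ for perfect $M$. The right adjoint of the former is evaluation at $\Fp$.

\medskip

\emph{Step 1: a presentation.} Set $\mathbf{V}(J)=\Fp[J]$ and $\mathbf{W}=y(\Sigma^n\mathbf{V})=y\mathbf{V}\otimes u(\Sigma^{-n}\Fp)$. Coordinatewise multiplication $\mathbf{V}^{\otimes p}\to\mathbf{V}$ is natural in partial injections and is $\mathbb{S}_p$-invariant. Together with the class $P^0x$, it defines
\[
P^0:\mathbf{W}\longrightarrow y\mathbf{V}\otimes u\Sym^p(\Sigma^{-n}\Fp)\longrightarrow\Sym^p\mathbf{W}.
\]
Let $\mathbf{R}$ be the pushout of algebras $1\leftarrow\Sym\mathbf{W}\to\Sym\mathbf{W}$, where the two maps are $0$ and $1-P^0$ on generators.

The functor $\mathbf{C}(J)=\Fp[K(\mathbf{V}(J),n)]$ is a coalgebra in $\C'$. The fundamental class $\mathbf{C}\to\Sigma^n\mathbf{V}$ gives an algebra map $\Sym\mathbf{W}\to y\mathbf{C}$. The obstruction to extending it to $\mathbf{R}$ is a homotopy class of maps $\mathbf{C}\to\Sigma^n\mathbf{V}$.

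Such a class is detected on the one-element set $*$. Indeed, the unit map from $\mathbf{V}$ to the right Kan extension $J\mapsto\Fp^{\mathsf{P}(J,*)}$ is a split injection. Its image consists of the functions vanishing on the empty partial map, and the constant functions form a complement. On $*$ the obstruction vanishes, because $P^0$ is the identity on the cohomology of spaces. We obtain an algebra map $\phi:\mathbf{R}\to y\mathbf{C}$. Write its cofiber as $\colim_\alpha yQ_\alpha$ with $Q_\alpha$ in $\C'$.

\medskip

\emph{Step 2: finite sets.} Let $J$ be finite and $Y=K(\Fp[J],n)$. On the evident generators $x_j$ of $\ev_J\mathbf{W}$, the map $P^0$ is $x_j\mapsto P^0x_j$. So $\ev_J\mathbf{R}=u(R^{\otimes J})$. The map $\ev_J\phi$ is adjoint to a map $R^{\otimes J}\to C^*(Y;\Fp)$, which is an equivalence by Theorem \ref{thm:Mandell} and the K\"unneth formula. Since $Y$ is of finite type, $uC^*(Y;\Fp)=\colim_jy(\tau_{\leq j}\Fp[Y])$. Hence the cofiber of $\ev_J\phi$ is $\colim_jy(\tau_{>j}\Fp[Y])$, which is negligible. In other words, $\{\pi_iQ_\alpha(J)\}$ is pro-zero for all $i$.

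\medskip

\emph{Step 3: arbitrary sets.} Fix $i$ and $\alpha$, and let $d$ bound the degree of $\pi_iQ_\alpha$. By Step 2, some transition map $\pi_iQ_\beta\to\pi_iQ_\alpha$ vanishes on a set with $d$ elements. By \ref{sub:degree}(a), it vanishes on every set. So $\ev_I\phi$ has negligible cofiber for every $I$.

Let $I$ be a basis of $V$. By Lemma \ref{lem:invisible}, $\T_B(K(V,n))$ is the space of algebra maps from $\ev_I\mathbf{R}$ to $B\otimes-$. This is the fiber of a pointed self-map of $\Omega^\infty\Sigma^n(V\otimes B)$, natural in $B$ and in inclusions of sets $I$. On homotopy groups the self-map is $\mathrm{id}_V\otimes(1-P^0)$ when $I$ is finite, and hence in general by naturality. It is therefore $\mathrm{id}_V\otimes\wp$ on $\pi_n$ and the identity on higher homotopy groups. The long exact sequence gives the result.
\end{proof}

\subsection{Rational coefficients}
Take $\Lambda=\Z$. Let $F$ be a free abelian group, let $n\geq1$, and put $N=\Sigma^nF$ and $Y=K(F,n)$. The fundamental class $\psi:\Z[Y]\to N$ gives an algebra map $\Sym(yN)\to y\Z[Y]$. It induces a map
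\begin{equation}\label{eq:linear}
\T_E(Y)\longrightarrow\Omega^\infty E(N),
\end{equation}
natural in the coefficient system $E$. Its restriction to $Y$ is $\Omega^\infty$ of the unit $N\to E(N)$.

\begin{proposition}\label{prop:rational}
If $E$ takes values in rational spectra, then \eqref{eq:linear} is an equivalence.
\end{proposition}

\begin{proof}
We show that $\Sym(yN)\to y\Z[Y]$ is $E$-invisible. Fix $M$ in $\C$ and put $E'=E(-\otimes M)$. This functor is exact and rational, and it lowers connectivity by a bounded amount. We must show that
\[
E'(\Z[Y])\longrightarrow\prod_{m\geq0}E'(N^{\otimes m})^{h\mathbb{S}_m}
\]
is an equivalence. Its components are induced by $\psi_m=\psi^{\otimes m}\circ\Delta$.

Let $D_m\subseteq\pi_{nm}N^{\otimes m}$ be the subgroup of $\mathbb{S}_m$-invariants, let $\iota:\Sigma^{nm}D_m\to N^{\otimes m}$ be the inclusion, and let $\nu:N^{\otimes m}\to\Sigma^{nm}D_m$ be the norm. Then $\nu\iota=m!$ and $\iota\nu=\sum_\sigma\sigma$. As $E'$ is rational, $\nu$ induces an equivalence $E'(N^{\otimes m})^{h\mathbb{S}_m}\simeq E'(\Sigma^{nm}D_m)$. Moreover, $E'$ commutes with products whose factors have connectivity tending to infinity. It thus suffices to prove that $E'$ inverts
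\[
\theta=(\nu\psi_m)_m:\Z[Y]\longrightarrow\prod_m\Sigma^{nm}D_m.
\]

Write $F=\Z[I]$. In each degree, $\pi_i\theta$ is the value at $I$ of a natural transformation between functors of finite degree on $\mathsf{P}$. For finite $I$, its source and target are finitely generated. It is then a rational isomorphism, because $H^*(Y;\Q)$ is the free graded commutative algebra on $H^n(Y;\Q)$. By \ref{sub:degree}(b), its kernel and cokernel have bounded exponent for all $I$.

So each homotopy group of the cofiber $Q$ of $\theta$ has bounded exponent. It follows that $E'(\tau_{\leq j}Q)=0$ for every $j$, and that $E'(Q)=\lim_jE'(\tau_{\leq j}Q)=0$.
\end{proof}

\section{Lie-type models for all spaces}

We first compute $\T_A$ for every ring in which $p$ is nilpotent. We then specialize to fields, and decide when the unit is an $\Fp$-equivalence.

\subsection{Rings in which $p$ is nilpotent}
For a commutative ring $A$ and a space $Y$, let $\Gamma_A(Y)$ be the space of global sections of the constant sheaf $\underline Y$ on the small \'etale site of $\operatorname{Spec}A$. The functor $\Gamma_A$ preserves finite limits.

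\begin{theorem}\label{thm:rings}
Let $A$ be a commutative ring in which $p$ is nilpotent, and let $X$ be a connected space. There is an equivalence
\[
\T_A(X)\simeq\lim_s\Gamma_{A/pA}(X_s),
\]
natural in $A$ and $X$. If $Y$ is $\Fp$-Postnikov, then $\T_A(Y)\simeq\Gamma_{A/pA}(Y)$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:AS} and Lemma \ref{lem:devissage}, the map $\T_B(X)\to\T_{\pi_0B}(X)$ is an equivalence for every connective $\mathbb{E}_\infty$-algebra $B$ over $\Fp$.

For $j\geq1$, the map $A/p^{j+1}A\to A/p^jA$ is a square-zero extension whose kernel $N$ is an $A/pA$-module. It is therefore a base change, among $\mathbb{E}_\infty$-algebras over $\Z$, of the trivial section $A/pA\to A/pA\oplus\Sigma N$ \cite[Section 7.4.1]{HA}. This section induces an equivalence on $\T$ by the previous paragraph. Since $E\mapsto\T_E$ preserves pullbacks, we get $\T_A(X)\simeq\T_{A/pA}(X)$. We may thus assume that $A$ is an $\Fp$-algebra.

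By faithfully flat descent, $A'\mapsto(A'\otimes-)$ is a sheaf of coefficient systems on \'etale $A$-algebras. Hence $A'\mapsto\T_{A'}(Y)$ is a sheaf of spaces for every $Y$, and the unit induces a map to it from $\underline Y$. Taking global sections gives $\gamma:\Gamma_A(Y)\to\T_A(Y)$.

Let $Y=K(V,n)$ with $n\geq2$. By Proposition \ref{prop:AS} and the Artin--Schreier sequence, the sheaf $\T_{(-)}(Y)$ is connected and truncated, and its only homotopy sheaf is $\underline V$ in degree $n$. The map from $\underline Y$ is an isomorphism on homotopy sheaves, so it is an equivalence. By Lemma \ref{lem:devissage}, $\gamma$ is an equivalence for all $\Fp$-Postnikov $Y$. Finally, $\T_A(X)\simeq\lim_s\T_A(X_s)$ by Proposition \ref{prop:formal}(2).
\end{proof}

\begin{remark}
For $p$-finite spaces, this \'etale description goes back to Lurie \cite{DAG}. The invariance under square-zero extensions expresses that chain coalgebras are formally \'etale, a notion studied by Riedel \cite{Rie}.
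\end{remark}

\subsection{The unit of the adjunction}
Let $\kk$ be a field of characteristic $p$ with absolute Galois group $G$. For truncated $Y$ we have $\Gamma_\kk(Y)=\colim_U\Map(B(G/U),Y)$. Recall that $H^1(G;\Fp)\cong\kk/\wp(\kk)$ and that $H^i(G;\Fp)=0$ for $i\geq2$ \cite[II.2.2]{Ser}.

\begin{theorem}\label{thm:fields}
For every simplicial set $X$ there is a natural equivalence
\[
\RL(X)\simeq\lim_s\colim_U\Map(B(G/U),X_s).
\]
If $d=\dim_{\Fp}\kk/\wp(\kk)$ is finite, then $\RL(X)\simeq\Map(\bigvee_dS^1,X^\wedge_p)$ naturally in $X$. Under this equivalence, the unit is the completion map followed by the inclusion of constant maps, and extension of scalars to an algebraic closure is evaluation at the base point. The same holds for $\mathcal{R}_*\mathcal{L}_*(X)$ when $X$ is pointed.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:comparison}, we may work with $\T_\kk$. All the functors in the statement preserve the decomposition into components, by Proposition \ref{prop:formal}(3). So we may assume that $X$ is connected, and the first formula is Theorem \ref{thm:rings}.

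If $d$ is finite, choose $g_1,\dots,g_d$ in $G$ such that evaluation at these elements is a bijection $H^1(G;\Fp)\to\Fp^d$. They define compatible pointed maps $\bigvee_dS^1\to B(G/U)$. These induce an isomorphism $H^*(G;V)\cong H^*(\bigvee_dS^1;V)$ for every $\Fp$-vector space $V$. By Lemma \ref{lem:devissage}, the resulting map $\Gamma_\kk(Y)\to\Map(\bigvee_dS^1,Y)$ is an equivalence for all $\Fp$-Postnikov $Y$. Now pass to the limit over $Y=X_s$. The unit and the extension of scalars have the stated form already on $\Gamma_\kk(Y)$.
\end{proof}

Theorems B and E of \cite{RiL} describe the homotopy groups of $\mathcal{R}(\mathfrak{g})$ and the mapping spaces into it, for any qp-complete $\mathfrak{g}$. Their topological consequences therefore hold with no assumption on the spaces.

\begin{corollary}
Suppose that $\wp(\kk)=\kk$. For every pointed simplicial set $X$ and every $n\geq1$, the group $\pi_n(X^\wedge_p)$ is in bijection with the set of representative elements of degree $n$ in $\mathcal{L}_*(X)$ up to interval equivalence. For all simplicial sets $X$ and $Y$,
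\[
\Map(X,Y^\wedge_p)\simeq\mathcal{R}\big(\hom(C^c_*(X),\mathcal{L}(Y))\big).
\]
\end{corollary}

\subsection{When the unit is an $\Fp$-equivalence}

\begin{theorem}\label{thm:sharp}
The unit $X\to\RL(X)$ is an $\Fp$-equivalence if and only if $\wp(\kk)=\kk$ and $X$ is $p$-good, or every component of $X$ is $\Fp$-acyclic.
\end{theorem}

\begin{proof}
We may assume that $X$ is connected. If $X$ is acyclic, then $\T_\kk(X)\simeq*$. If $\wp(\kk)=\kk$, the claim is Theorem \ref{thm:fields} with $d=0$. It remains to treat the case where $\wp(\kk)\neq\kk$ and there is a least $n\geq1$ with $\widetilde H_n(X;\Fp)\neq0$. We show that $\widetilde H_{n-1}(\T_\kk(X);\Fp)\neq0$, so that the unit is not an $\Fp$-equivalence.

The tower $K(\Z/p^r,1)$ is an $\Fp$-approximation of $S^1$, and $\pi_0\T_\kk(K(\Z/p^r,1))=H^1(G;\Z/p^r)$ by Theorem \ref{thm:rings}. Since $H^2(G;\Fp)=0$, the transition maps between these groups are onto. Therefore
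\begin{equation}\label{eq:onto}
\pi_0\T_\kk(S^1)\longrightarrow\pi_0\T_\kk(K(\Fp,1))=\kk/\wp(\kk)
\end{equation}
is onto.

If $n\geq2$, then $X$ is $p$-good and $X^\wedge_p$ is $(n-1)$-connected \cite[I.6.1 and VII.3.2]{BK}. As $\T_\kk$ inverts $\Fp$-equivalences, we may assume in all cases that $X$ is $(n-1)$-connected. By the Hurewicz theorem, there are maps $S^n\to X\to K(\Fp,n)$ whose composite is the fundamental class. Loop $n-1$ times, and use Proposition \ref{prop:formal}(1) and the surjectivity of \eqref{eq:onto}. We find that
\[
\pi_{n-1}\T_\kk(X)\longrightarrow\pi_{n-1}\T_\kk(K(\Fp,n))=\kk/\wp(\kk)
\]
is onto. If $n=1$, then $\T_\kk(X)$ is disconnected. If $n\geq2$, the target is the first nonzero homotopy group of $\T_\kk(K(\Fp,n))$, and it is an $\Fp$-vector space. It thus injects into mod $p$ homology, which proves the claim.
\end{proof}

\begin{corollary}
Suppose that $\wp(\kk)=\kk$. Then $\Map(\kk[X],\kk[Y])\simeq\Map(X,Y^\wedge_p)$ for all spaces $X$ and $Y$. The spaces $Y$ for which $Y\to Y^\wedge_p$ is an equivalence form the largest full subcategory containing the point on which $\kk[-]$ is fully faithful.
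\end{corollary}

\begin{proof}
The formula follows from $\T_\kk(Y)\simeq Y^\wedge_p$ by adjunction. For maximality, take $X=*$.
\end{proof}

\begin{example}
Let $\wp(\kk)=\kk$. Spaces with finite fundamental group are $p$-good \cite[VII.5.1]{BK}, so their units are $\Fp$-equivalences. This covers $\mathbb{RP}^2$ at $p=2$, which is not nilpotent even after completion. On the other hand, $S^1\vee S^1$ is not $p$-good \cite{Bou92}, so its unit is not an $\Fp$-equivalence over any field of characteristic $p$.
\end{example}

\section{Integral chains}

In this section we assemble the rational and $p$-adic computations. We then determine which spaces have equivalent chain coalgebras.

\subsection{The arithmetic square}
Take $\Lambda=\Z$, and consider the coefficient systems
\[
M\longmapsto\widehat M=\prod_p\lim_r\,(\Z/p^r\otimes M)\qquad\text{and}\qquad M\longmapsto\Q\otimes\widehat M.
\]
We denote the associated functors by $\T_{\widehat\Z}$ and $\T_\A$. For connected $X$, we have $\widehat X=\prod_pX^\wedge_p\simeq\prod_p\T_{\overline{\mathbb{F}}_p}(X)$ by Theorem \ref{thm:fields}. So $X\mapsto\widehat X$ satisfies Proposition \ref{prop:formal}(1) and (2) with $\Lambda=\Z$.

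We use one classical fact \cite[Section 4]{Bou75}, \cite[Chapters 10--11]{MP}. If $X$ is connected and nilpotent, then so is $\widehat X$, and $X\to\widehat X$ is the localization with respect to homology with coefficients in $\bigoplus_p\Fp$.

\begin{theorem}\label{thm:integral}
For every connected space $X$ there is a natural equivalence
\[
\T_\Z(X)\simeq\Z_\infty X\times_{\widehat X}\widehat X^{S^1},
\]
where $\widehat X^{S^1}\to\widehat X$ is evaluation at the base point. Let $r:\T_\Z(X)\to\Z_\infty X$ be the projection. If $X$ is $\Z$-Postnikov and $\kk$ is $\Q$ or $\overline{\mathbb{F}}_p$, then extension of scalars $\T_\Z(X)\to\T_\kk(X)$ is the composite of $r$ with the unit $X\to\T_\kk(X)$.
\end{theorem}

\begin{proof}
The fracture square $M\simeq(\Q\otimes M)\times_{\Q\otimes\widehat M}\widehat M$ is a pullback of coefficient systems. By Theorems \ref{thm:rings} and \ref{thm:fields}, we have $\T_{\widehat\Z}(X)\simeq\prod_p\T_{\Fp}(X)\simeq\widehat X^{S^1}$. Hence
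\begin{equation}\label{eq:fracture}
\T_\Z(X)\simeq\T_\Q(X)\times_{\T_\A(X)}\widehat X^{S^1},
\end{equation}
for some natural map $a:\widehat X^{S^1}\to\T_\A(X)$. Let $c:\widehat X\to\widehat X^{S^1}$ be the inclusion of constant loops, and let $e$ be evaluation at the base point. Using the map $ac$, define
\[
\Pi(X)=\T_\Q(X)\times_{\T_\A(X)}\widehat X.
\]

\emph{Step 1: $X\to\Pi(X)$ is an equivalence if $X$ is $\Z$-Postnikov.} The functor $\Pi$ satisfies Proposition \ref{prop:formal}(1). By Lemma \ref{lem:devissage}, we may assume that $X=K(F,n)$ with $F$ free and $n\geq2$. Put $N=\Sigma^nF$. The maps \eqref{eq:linear} send the diagram defining $\Pi(X)$ to
\[
\Omega^\infty(\Q\otimes N)\longrightarrow\Omega^\infty(\Q\otimes\widehat N)\longleftarrow\Omega^\infty\widehat N.
\]
On the first two terms they are equivalences, by Proposition \ref{prop:rational}. On the third we obtain a map $\widehat X\to\Omega^\infty\widehat N$ under $X$. Both spaces are the localization of $X$ recalled above, so this map is an equivalence too. Thus $\Pi(X)\simeq\Omega^\infty N$. The map from $X$ induces the identity of $F$ on $\pi_n$, as one sees after projecting to $\Q\otimes F$.

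\medskip

\emph{Step 2: $a\simeq ace$, naturally in connected nilpotent $X$.} The fiber $Q$ of $\Z[X]\to\Z[\widehat X]$ has trivial homology mod $p$ for every $p$. So the completion of $Q\otimes M$ vanishes for all $M$, and Lemma \ref{lem:invisible}(1) gives $\T_\A(X)\simeq\T_\A(\widehat X)$. Therefore both the source and the target of $a$ factor through the localization $X\mapsto\widehat X$. Natural transformations between them may then be computed on the subcategory of local nilpotent spaces.

On this subcategory the free loop functor is corepresented by $\widehat{S^1}$. By the Yoneda lemma and Proposition \ref{prop:rational}, the space of natural transformations $\widehat X^{S^1}\to\T_\A(X)$ is
\[
\T_\A(\widehat{S^1})\simeq\T_\A(S^1)\simeq K(\Q\otimes\widehat\Z,1).
\]
This space is connected, so $a$ and $ace$ are homotopic. We fix such a homotopy.

\medskip

\emph{Step 3.} For $\Z$-Postnikov $X$, equation \eqref{eq:fracture} and the two steps give
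\[
\T_\Z(X)\simeq\Pi(X)\times_{\widehat X}\widehat X^{S^1}\simeq X\times_{\widehat X}\widehat X^{S^1}.
\]
The components of $r:\T_\Z(X)\to\Pi(X)$ are the map to $\T_\Q(X)$ and the map to $\widehat X^{S^1}$ followed by $e$. The latter is extension of scalars to the fields $\overline{\mathbb{F}}_p$, by Theorem \ref{thm:fields}. This proves the last assertion.

For general $X$, take the limit over the tower $(X^\Z_s)$. By Proposition \ref{prop:formal}(2), the spaces $\T_\Z(X^\Z_s)$ converge to $\T_\Z(X)$ and the spaces $\widehat{X^\Z_s}$ converge to $\widehat X$. The tower itself converges to $\Z_\infty X$.
\end{proof}

\begin{corollary}
Let $Y$ be a nilpotent space. For every space $X$, the map $\Map(X,Y)\to\Map(\Z[X],\Z[Y])$ has a natural retraction. In particular, $\Z[-]$ is faithful on the homotopy category of nilpotent spaces.
\end{corollary}

\begin{proof}
We have $Y\simeq\Z_\infty Y$ \cite[Chapter V]{BK}. So $r$, applied to each component, is a retraction of the unit $Y\to\T_\Z(Y)$.
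\end{proof}

\subsection{The information contained in a chain coalgebra}

\begin{theorem}\label{thm:classification}
Let $(A,\Lambda)$ be $(\Z,\Z)$, or $(\kk,\Fp)$ with $\kk$ a field of characteristic $p$. For connected spaces $X$ and $Y$, the following are equivalent.
\begin{enumerate}
\item The coalgebras $A[X]$ and $A[Y]$ are equivalent.
\item There is a map $X\to\Lambda_\infty Y$ which makes $(Y^\Lambda_s)$ a $\Lambda$-approximation of $X$.
\item The pro-spaces $\{X^\Lambda_s\}$ and $\{Y^\Lambda_s\}$ are equivalent.
\end{enumerate}
In particular, nilpotent spaces with equivalent integral chain coalgebras are weakly equivalent.
\end{theorem}

\begin{proof}
Write $\eta_s:Y\to Y^\Lambda_s$ for the structure maps. A map $g:X\to\Lambda_\infty Y$ has components $g_s:X\to Y^\Lambda_s$.

(2)$\Leftrightarrow$(3). This is the tower lemma of \cite[III.6]{BK}. If $(Z_s)$ is a $\Lambda$-approximation of $X$, then $\colim_s\Map(Z_s,Z)\to\Map(X,Z)$ is an equivalence when $Z$ is an Eilenberg--MacLane space of a $\Lambda$-module. By Lemma \ref{lem:devissage}, it is an equivalence for all $\Lambda$-Postnikov $Z$. Under (2), both towers thus pro-represent the same functor on $\Lambda$-Postnikov spaces, which gives (3). The converse is immediate.

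(2)$\Rightarrow$(1). Compose $g$ with $\lim_sY^\Lambda_s\to\lim_s\T_A(Y^\Lambda_s)\simeq\T_A(Y)$. The adjoint is a coalgebra map $f:A[X]\to A[Y]$ with $A[\eta_s]f\simeq A[g_s]$, compatibly in $s$. Both $(\eta_s)$ and $(g_s)$ induce pro-isomorphisms on $H_*(-;A)$, so $f$ is an equivalence.

(1)$\Rightarrow$(2). Let $f:A[X]\to A[Y]$ be an equivalence. If $A=\kk$, we may extend scalars and assume that $\kk$ is algebraically closed. The adjoint of $f$ is then a map $g:X\to\T_\kk(Y)\simeq Y^\wedge_p$ with $\kk[g_s]\simeq\kk[\eta_s]f$, and (2) follows.

If $A=\Z$, let $g$ be the adjoint of $f$ followed by $r$. By the last assertion of Theorem \ref{thm:integral}, applied to $Y^\Z_s$, we have
\[
\kk[g_s]\simeq\kk[\eta_s]\circ(\kk\otimes f)\qquad\text{for }\kk=\Q\text{ and }\kk=\overline{\mathbb{F}}_p.
\]
The maps $g_s$ define a map of complexes $g':\Z[X]\to\lim_s\Z[Y^\Z_s]\simeq\Z[Y]$ with $\Z[\eta_s]g'\simeq\Z[g_s]$. For each $i$ and $\kk$, the map $H_i(\eta_s;\kk)$ is injective when $s$ is large, since $(\eta_s)$ is an approximation. Hence $g'$ and $f$ agree on homology with coefficients in each of these fields. So $g'$ is an equivalence, which proves (2).

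Finally, an equivalence of integral chain coalgebras restricts to equivalences between the components, by Proposition \ref{prop:formal}(3). For connected nilpotent spaces, (3) gives $X\simeq\Z_\infty X\simeq\Z_\infty Y\simeq Y$.
\end{proof}

Let $L_p$ denote Bousfield's localization with respect to mod $p$ homology. The coalgebra $\kk[X]$ depends only on $L_pX$, and we now show that it contains strictly less information. Call a group homomorphism an \emph{$H\Fp$-map} if it is bijective on $H_1(-;\Fp)$ and onto on $H_2(-;\Fp)$. Let $W=S^1\vee S^1$, and let $\widehat F$ be the free pro-$p$ group of rank two. We use three published facts.
\begin{enumerate}
\item[(i)] Fundamental groups of $L_p$-local spaces are local with respect to $H\Fp$-maps \cite[Section 5]{Bou75}. So an $H\Fp$-map between two such groups is an isomorphism.
\item[(ii)] The map $\pi_1L_pW\to\pi_1W^\wedge_p=\widehat F$ is onto \cite[IV.5.3]{BK}, \cite[Sections 2--3]{Bou77}.
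\item[(iii)] The discrete homology group $H_2(\widehat F;\Fp)$ is nonzero \cite{IM}.
\end{enumerate}

\begin{theorem}\label{thm:example}
There is a space $X$ such that $\kk[X]\simeq\kk[W\vee S^2]$ for every field $\kk$ of characteristic $p$, but $L_pX\not\simeq L_p(W\vee S^2)$.
\end{theorem}

\begin{proof}
Put $Z=L_pW$, so that $Z^\wedge_p\simeq W^\wedge_p$. Since $H_2(Z;\Fp)=0$, Hopf's exact sequence gives $H_2(\pi_1Z;\Fp)=0$. By (ii) and (iii), the surjection $\pi_1Z\to\widehat F$ is not injective. Choose $w\neq1$ in its kernel, and let $X=Z\cup_we^2$.

The unit $Z\to\T_\kk(Z)$ factors through $Z^\wedge_p$, where $w$ becomes null-homotopic. So the coalgebra map $\kk[w]:\kk[S^1]\to\kk[Z]$ is homotopic to the one induced by a constant loop. As $\kk[-]$ preserves pushouts, $\kk[X]\simeq\kk[Z\vee S^2]\simeq\kk[W\vee S^2]$.

Suppose that $L_pX\simeq L_p(W\vee S^2)$. Then $H_2(L_pX;\Fp)$ is spanned by a spherical class, so $H_2(\pi_1L_pX;\Fp)=0$. The loop $w$ vanishes in $H_1(Z;\Fp)$, because it dies in $\widehat F$. So $\pi_1Z\to\pi_1L_pX$ is bijective on $H_1(-;\Fp)$, and is therefore an $H\Fp$-map. By (i) it is an isomorphism. But it kills $w$, which is a contradiction.
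\end{proof}

\textbf{Relationship with previous work on coalgebras.} Goerss \cite{Goe} proved that \emph{simplicial} cocommutative coalgebras over an algebraically closed field of characteristic $p$ model all $L_p$-local spaces, and Stelzer \cite{Ste} gave an integral version. Theorem \ref{thm:example} shows that Goerss' theorem has no analogue for $\mathbb{E}_\infty$-coalgebras. Smith \cite{Smi} studies $\Z$-completions through a special class of strict coalgebras over the Barratt--Eccles operad, whereas we allow arbitrary equivalences of $\mathbb{E}_\infty$-coalgebras. Nikolaus \cite{Nik} has announced joint work with Riedel extending theorems of Mandell and Yuan beyond finite spaces. We have not seen this work, which may overlap with the nilpotent case of this section.

\end{document}
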